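\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3.2cm,right=3.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\tensor}{\otimes}
\DeclareMathOperator{\Tmf}{Tmf}
\DeclareMathOperator{\Gal}{Gal}
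\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ct}{ct}

\begin{document}
\title{Modular forms of weight one: Torsion and large Galois images}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for infinitely many primes $p$ there is a cuspidal eigenform of weight one in characteristic $p$ whose Galois representation has large image, and that such forms occur at almost every level. In particular, for infinitely many $p$ some $PSL_2(\F_{p^d})$ or $PGL_2(\F_{p^d})$ is the Galois group of an extension of $\Q$ that is unramified at $p$. The forms appear as torsion in $\pi_1\Tmf_1(n)$, and their existence is forced by the class groups of cyclotomic fields.
\end{abstract}
\tableofcontents

\section{Introduction}
Modular forms of weight one have a life of their own in positive characteristic. If $n\geq 5$ and $p\nmid n$, every cusp form for $\Gamma_1(n)$ over $\F_p$ of weight at least two lifts to characteristic zero. Mestre discovered that this can fail in weight one \cite[Appendix A]{Edi}. The failure is measured by the $p$-torsion in the coherent cohomology group $H^1(X_1(n);\omega)$. This group is also $\pi_1$ of the spectrum $\Tmf_1(n)$ of topological modular forms with level structure, and Meier \cite{Mei} proved that its torsion is the only obstruction to decomposing $\Tmf_1(n)$ into standard pieces. One would thus like to know how often there is torsion and what it consists of.

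The natural way to sort the torsion is by Galois representations. An eigenform $f$ of weight one and level $n$ over $\Fb_p$ gives rise to a semisimple representation
\[\rho_f\colon \Gal(\overline{\Q}/\Q)\to GL_2(\Fb_p)\]
that is unramified outside $n$, and in particular unramified at $p$. We call $f$ \emph{large} if the projective image of $\rho_f$ is conjugate to $PSL_2(\F_{p^d})$ or $PGL_2(\F_{p^d})$ for some $d\geq 1$. In characteristic zero, a cuspidal eigenform of weight one has projective image dihedral, $A_4$, $S_4$ or $A_5$ \cite{DS}. For $p\geq 7$, a large form is therefore not congruent to a classical eigenform of weight one of any level.

This is also what makes large forms hard to produce. Forms of weight one in characteristic zero have small image, while the reductions of the representations attached to forms of higher weight are typically ramified at $p$. The known examples come from explicit calculations. Mestre's form has $(n,p)=(1429,2)$. Buzzard \cite{Buz} found one with $(n,p) = (82,199)$, and Schaeffer \cite{Sch} computed many more, for example with $p=74873$. Arias-de-Reyna, Legrand and Wiese \cite{ALW} obtained infinite families of non-liftable forms for $p=3,5,7$ and $11$ by specializing Galois extensions of $\Q(T)$. To our knowledge, large forms were known to exist for only finitely many $p$. Our main result is the following.

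\begin{thm}\label{thm:main}
There are infinitely many primes $p$ for which there is a large cuspidal eigenform of weight one over $\Fb_p$ of level prime to $p$. More precisely, let $B$ be any number.
\begin{enumerate}
\item There are four distinct primes $p,q_0,q_1,q_2>B$ and a large cuspidal eigenform of weight one and level $q_0q_1q_2$ over $\Fb_p$.
\item For almost all $n$, there are a prime $p>B$ not dividing $n$ and a large cuspidal eigenform of weight one and level $n$ over $\Fb_p$.
\end{enumerate}
\end{thm}

This has a consequence for the inverse Galois problem with restricted ramification, whose statement does not mention modular forms.

\begin{cor}\label{cor:galois}
For infinitely many primes $p$ there is a Galois extension of $\Q$ with group $PSL_2(\F_{p^d})$ or $PGL_2(\F_{p^d})$, for some $d\geq 1$, that is unramified at $p$. It can be chosen to be tamely ramified, ramified at no more than three primes, and unramified at any given finite set of primes.
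\end{cor}

Our method does not allow us to prescribe $p$ or $d$. In particular, we do not settle whether there are large forms for every $p$.

\subsection*{A reciprocity law}
We do not exhibit any large form. Instead, we show that the torsion at all primes together satisfies a relation that the remaining forms cannot satisfy on their own.

Let $q_0\equiv 11 \bmod 12$ be a prime and let $\chi$ be a Dirichlet character modulo $q_0$ of order $2m$ with $m>1$. Let $N$ be a squarefree multiple of $q_0$, and set $K = \Q(\zeta_m)$ and $A=\Z[\zeta_m,\tfrac1{6mN}]$. The cusp forms of weight one, level $N$ and character $\chi$ modulo all nonzero ideals of $A$ assemble into one module $S_1(N,\chi;K/A)$.

\begin{thm}\label{thm:reciprocity}
The $A$-module $S_1(N,\chi;K/A)$ is finite. If $n_{\pp}$ is the length of its $\pp$-primary part, then the class of the ideal $\prod_{\pp}\pp^{n_{\pp}}$ in $\Pic(A)$ is killed by a power of $m$.
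\end{thm}

For these characters, every eigenform is either large or the reduction of an Eisenstein series. Given a suitable prime $\rr$ of $K$, we construct levels at which the new Eisenstein forms contribute exactly the factor $\rr\overline{\rr}$ to the product (Theorem \ref{thm:prescribed}). Now take a character of order $3$ of the class group of $K$ that is trivial on all primes above the rational primes up to $B$, but not on $\rr\overline{\rr}$. The relation can then only hold if there is a large form modulo some prime bigger than $B$. The argument resembles Euclid's proof that there are infinitely many primes, in the version for primes congruent to $3$ modulo $4$.

The ingredients have well-known precursors. Chinburg, Pappas and Taylor \cite{CPT} used an equivariant Riemann--Roch theorem to study the ideal classes of lattices of modular forms. Theorem \ref{thm:reciprocity} rests on the elementary prime-to-$m$ part of this circle of ideas. The analysis of the Eisenstein forms follows the tradition started by Mazur \cite{Maz}. It uses pseudo-representations, as Wake and Wang-Erickson \cite{WWE} do at squarefree level in weight two; see also \cite{BK} for weight one. We rely on the theorem of Calegari and Specter \cite{CS} that pseudo-representations of weight one are unramified at $p$, and we choose an auxiliary prime to kill a dual Selmer class in the manner of Wiles \cite{Wil95}. The new step is to play an exact Eisenstein computation against the class group.

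\subsection*{Topological modular forms}
Let $l$ be a prime not dividing $n\geq 2$. By \cite[Theorem 1.3]{Mei}, the $\Tmf$-module $\Tmf_1(n)_{(l)}$ is a sum of shifts of $\Tmf_1(3)_{(2)}$, $\Tmf_1(2)_{(3)}$ or $\Tmf_{(l)}$ (for $l=2$, $l=3$ and $l>3$, respectively) exactly when $\pi_1\Tmf_1(n)$ has no $l$-torsion. We say in this case that $\Tmf_1(n)$ \emph{splits at $l$}. Although it does so for all small $n$, this behaviour is exceptional.

\begin{thm}\label{thm:tmf}
For every prime $l$ and almost all $n$ prime to $l$, the spectrum $\Tmf_1(n)$ does not split at $l$.
\end{thm}

This is much easier than Theorem \ref{thm:main}, as Eisenstein congruences suffice to prove it. Theorem \ref{thm:main} says that such congruences do not account for the whole obstruction. For almost all $n$, part of the torsion in $\pi_1\Tmf_1(n)$ has Hecke eigenvalues that are not the reductions of those of any classical form of weight one.

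\subsection*{Structure of the article}
Section \ref{sec:forms} collects what we need about forms of weight one and divides the torsion into an Eisenstein part and a large part. In Section \ref{sec:reciprocity}, we prove Theorem \ref{thm:reciprocity}. Section \ref{sec:eisenstein} contains the computation of the Eisenstein part and can be read independently of Section \ref{sec:reciprocity}. In Section \ref{sec:existence}, we construct the class group characters and deduce the remaining results above.

\subsection*{Conventions}
\begin{itemize}
\item ``Almost all'' means all outside a set of natural density zero.
\item Modular forms are meant in the sense of Katz. As the letter $q$ is used for primes, we speak of Fourier expansions and write $a_i(f)$ for their coefficients.
\item $G_N$ is the Galois group of the maximal extension of $\Q$ unramified outside $N$ and $\infty$. All representations and cochains are continuous.
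\item Frobenius elements are arithmetic. We view Dirichlet characters as Galois characters via $\chi(\Frob_s)=\chi(s)$ and denote their reductions by the same letter.
\item A bar over an ideal of $K$ denotes complex conjugation.
\end{itemize}

\section{Modular forms of weight one}\label{sec:forms}
The aim of this section is to define two numbers $e_{\pp}(N)$ and $\lambda_{\pp}(N)$, which count the Eisenstein and the large forms modulo powers of a prime $\pp$, and to establish their basic properties.

\subsection{Definitions and basic properties}
For $n\geq 5$, let $X_1(n)$ be the smooth projective curve over $\Z[\tfrac1n]$ that compactifies the moduli of pairs $(E,\iota)$, where $E$ is an elliptic curve and $\iota\colon\mu_n\to E$ is an embedding.\footnote{In \cite{Mei}, points of order $n$ are used instead. The two models become isomorphic over $\Z[\tfrac1n,\zeta_n]$, so the choice does not affect whether $H^1(X_1(n);\omega)$ has $p$-torsion.} Let $\omega$ be the Hodge bundle and $D$ the divisor of cusps. For a $\Z[\tfrac1n]$-module $V$, set
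\[M_k(n;V) = H^0(X_1(n);\omega^{\tensor k}\tensor V)\quad\text{and}\quad S_k(n;V) = H^0(X_1(n);\omega^{\tensor k}(-D)\tensor V).\]
We refer to \cite{Kat73} and \cite{Gro} for the expansion principle, the Kodaira--Spencer isomorphism $\omega^{\tensor 2}\cong\Omega^1(D)$, and the operators $\langle d\rangle$, $T_s$ and $U_q$. An \emph{eigenform} in characteristic $p$ is a nonzero eigenvector of the diamond operators and of the $T_s$ for all primes $s\nmid np$.

\begin{lemma}\label{lem:theta}
Let $p\geq 5$ and $f\in M_1(n;\Fb_p)$. If $a_i(f)=0$ for all $i$ prime to $p$, then $f=0$.
\end{lemma}
\begin{proof}
The hypothesis says that $f$ is killed by the theta operator. By the main theorem of \cite{Kat77}, this operator does not kill a form whose weight is prime to $p$ and which is not divisible by the Hasse invariant. A nonzero form of weight one is of this kind, since the Hasse invariant has weight $p-1>1$.
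\end{proof}

\begin{lemma}\label{lem:lift}
Suppose that $p\nmid n$ and that $H^1(X_1(n);\omega)$ has no $p$-torsion. Then for every eigenform $f\in S_1(n;\Fb_p)$, the representation $\rho_f$ is the semisimplified reduction of an irreducible representation with finite image in characteristic zero.
\end{lemma}
\begin{proof}
By Serre duality, $H^1(X_1(n);\omega)\tensor\F_p$ is dual to $S_1(n;\F_p)$, and likewise over $\Q$. Thus $S_1(n;\F_p)$ and $S_1(n;\Q)$ have the same dimension, and every cusp form over $\F_p$ lifts. By \cite[Lemme 6.11]{DS}, the eigenvalues of $f$ lift to those of a cuspidal eigenform in characteristic zero. Now apply \cite[Th\'eor\`eme 4.1]{DS}.
\end{proof}

In particular, a large form of level $n$ over $\Fb_p$ with $p\geq 7$ forces $p$-torsion in $\pi_1\Tmf_1(n)$.

\subsection{Forms with character}\label{sec:character}
Until the end of Section \ref{sec:eisenstein}, we fix a prime $q_0\equiv 11\bmod 12$ and a character $\chi$ modulo $q_0$ of order $2m$ with $m>1$. Since $2m$ divides $q_0-1$, the number $m$ is prime to $6$. The character $\varepsilon=\chi^m$ is the Legendre symbol, so $\varepsilon$ and $\chi$ are odd. The letter $N$ always denotes a squarefree multiple of $q_0$. As before, $K=\Q(\zeta_m)$ and $A = \Z[\zeta_m,\tfrac1{6mN}]$.

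\begin{lemma}\label{lem:free}
The group $(\Z/N)^\times/\{\pm1\}$ acts freely on $X_1(N)$ over $\Z[\tfrac1{6N}]$.
\end{lemma}
\begin{proof}
The stabilizer in $(\Z/N)^\times$ of a geometric point $(E,\iota)$ is the group of automorphisms of $E$ preserving the image of $\iota$. Its order divides $12$. As $q_0\geq 5$, it acts faithfully on $\mu_{q_0}$. Hence its order divides $\gcd(12,q_0-1)=2$.

The scheme of cusps is finite \'etale, so we can study it over $\C$. If $N$ has $\nu$ prime factors, then $\Gamma_1(N)$ has $2^{\nu}\varphi(N)/2$ cusps and $\Gamma_0(N)$ has $2^{\nu}$ cusps \cite[Section 3.8]{DiSh}. Thus all orbits are free.
\end{proof}

The quotient map $\pi\colon X_1(N)\to X_0(N)$ is therefore an \'etale Galois cover of smooth projective curves. For $\eta\in\{\chi,\chi^{-1},\varepsilon\}$, let $\omega_\eta$ be the $\eta$-eigensheaf of $\pi_*\omega$ on $X_0(N)_A$. Since $-1$ acts on $\omega$ by $-1 = \eta(-1)$, Galois descent shows that $\omega_\eta$ is a line bundle. It also shows that for every $A$-module $V$, the $\eta$-eigenspaces in $M_1(N;V)$ and $S_1(N;V)$ are
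\begin{align*}
M_1(N,\eta;V) &= H^0(X_0(N)_A;\omega_\eta\tensor V),\\
S_1(N,\eta;V) &= H^0(X_0(N)_A;\omega_\eta(-D_0)\tensor V),
\end{align*}
where $D_0$ is the divisor of cusps. The Kodaira--Spencer isomorphism descends to an isomorphism $\omega_\chi\tensor\omega_{\chi^{-1}}\cong\Omega^1(D_0)$. We define the finitely generated $A$-module
\[P(N) = H^1(X_0(N)_A;\omega_{\chi^{-1}}).\]
Grothendieck duality gives a natural isomorphism
\begin{equation}\label{eq:duality}
S_1(N,\chi;V)\cong\Hom_A(P(N),V).
\end{equation}

We will also need the Eisenstein series
\[E_\chi(z) = \tfrac12L(0,\chi)+\sum_{i\geq 1}\Big(\sum_{d|i}\chi(d)\Big)e^{2\pi\sqrt{-1}\,iz}\]
of weight one, level $q_0$ and character $\chi$. The number $L(0,\chi)$ is nonzero and lies in $\Z[\zeta_m,\tfrac1{q_0}]$. We write $(V_df)(z) = f(dz)$.

\subsection{Galois representations}
Let $\pp$ be a maximal ideal of $A$ with residue characteristic $p$, so that $p\nmid 6mN$. Let $A_{\pp}\subset K_{\pp}$ be the completions and set
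\[S_{\pp}(N) = S_1(N,\chi;K_{\pp}/A_{\pp}).\]
Its $\pp^j$-torsion is isomorphic to $S_1(N,\chi;A/\pp^j)$. Let $\T_{\pp}(N)$ be the $A_{\pp}$-algebra of endomorphisms of $S_{\pp}(N)$ generated by the $T_s$ for $s\nmid Np$ and the $U_q$ for $q|N$. It is commutative, and it is finite over $A_{\pp}$ by \eqref{eq:duality}.

By a \emph{pseudo-character with determinant $\chi$} we mean a continuous class function $t$ on a Galois group with $t(1)=2$ and $t(g)t(h) = t(gh)+\chi(g)t(g^{-1}h)$.

\begin{prop}\label{prop:pseudo}
There is a pseudo-character $t\colon G_N\to\T_{\pp}(N)$ with determinant $\chi$ such that
\begin{enumerate}
\item $t(\Frob_s) = T_s$ for all primes $s\nmid Np$,
\item $t(\sigma) = 1+\chi(\sigma)$ for every $\sigma$ in an inertia group at a prime $q|N$, and
\item $U_q^2-t(\phi)U_q+\chi(\phi) = 0$ for every $q|N$ and every lift $\phi$ of Frobenius at $q$.
\end{enumerate}
\end{prop}
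\begin{proof}
Calegari and Specter \cite[Theorem 1.1]{CS} construct a pseudo-character of $G_N$ with values in the Hecke algebra of $M_1(N;K_{\pp}/A_{\pp})$, with trace $T_s$ and determinant $\langle s\rangle$ at $\Frob_s$. By the Chebotarev density theorem, the traces lie in the algebra generated by the $T_s$ with $s\nmid Np$. Restricting to $S_{\pp}(N)$, we obtain $t$ and item 1.

It suffices to check the other two items on $S_1(N,\chi;A/\pp^j)$ for every $j$. Set $k = 1+(p-1)p^{j-1}$. The $p^{j-1}$-th power of the normalized Eisenstein series of level one and weight $p-1$ has expansion $1$ modulo $p^j$. Multiplying with it gives a Hecke equivariant embedding
\[S_1(N,\chi;A/\pp^j)\hookrightarrow S_k(N,\chi;A/\pp^j) = S_k(N,\chi;A_{\pp})/\pp^j.\]
The equality holds because the relevant line bundle on $X_0(N)$ has larger degree than $\Omega^1$. The $(k-1)$-th power of the $p$-adic cyclotomic character is trivial modulo $p^j$. Using Chebotarev again, we are reduced to the corresponding identities for the traces and determinants of the $p$-adic representations $\rho_g$, where $g$ runs over the newforms of weight $k$, character $\chi$ and level dividing $N$.

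If $q$ does not divide the level of $g$, then $\rho_g$ is unramified at $q$, and on the space of oldforms belonging to $g$ the operator $U_q$ satisfies the characteristic polynomial of $\rho_g(\phi)$. Otherwise $U_q$ acts on this space by $a_q(g)$. As the level is squarefree, the restriction of $\rho_g$ to the decomposition group then has an unramified one-dimensional quotient on which $\phi$ acts by $a_q(g)$ \cite{Car}. In both cases, the two identities follow.
\end{proof}

Our choice of $\chi$ leaves only two possibilities for the image of a Galois representation.

\begin{lemma}\label{lem:dichotomy}
Let $\Omega$ be an algebraically closed field that is an $A$-algebra. Let $\rho\colon G_N\to GL_2(\Omega)$ be semisimple with finite image and determinant $\chi$, and assume that $\tr\rho = 1+\chi$ on all inertia groups. Then either $\rho\cong 1\oplus\chi$, or $\Omega$ has characteristic $p>0$ and the projective image of $\rho$ is conjugate to some $PSL_2(\F_{p^d})$ or $PGL_2(\F_{p^d})$.
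\end{lemma}
\begin{proof}
An element $\sigma$ of an inertia group has eigenvalues $1$ and $\chi(\sigma)$. Suppose first that $\rho$ is a sum of two characters. Both are unramified outside $q_0$, and the inertia group at $q_0$ is contained in the union of their kernels. So one of them is unramified at all primes and hence trivial.

Now let $\rho$ be irreducible. By the classification of the finite subgroups of $PGL_2(\Omega)$ due to Klein and Dickson, we have to exclude $A_4$, $S_4$, $A_5$ and the dihedral groups of order invertible in $\Omega$. The first three are impossible, since inertia at $q_0$ provides an element of order $2m\geq 10$. In the dihedral case, the image of $\rho$ contains no nontrivial unipotent element. Thus $\rho$ is unramified outside $q_0$, and the projective image of inertia at $q_0$ is cyclic of order $2m>2$. It lies in the subgroup of rotations. This subgroup then corresponds to a quadratic field unramified at all primes, which does not exist.
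\end{proof}

\begin{cor}\label{cor:finite}
The spaces $S_1(N,\chi^{\pm1};\C)$ vanish, and $P(N)$ is finite.
\end{cor}
\begin{proof}
A cuspidal eigenform with character $\chi$ would give an irreducible representation with finite image, whose Artin conductor divides $N$ \cite[Th\'eor\`emes 4.1 and 4.6]{DS}. As $N$ is squarefree, every inertia group would fix a nonzero vector. This contradicts Lemma \ref{lem:dichotomy}. The same applies to $\chi^{-1}$, and the finiteness follows from \eqref{eq:duality}.
\end{proof}

Thus $S_{\pp}(N)$ is finite, of the same length as the $\pp$-primary part of $P(N)$. It is the sum of its localizations at the maximal ideals of $\T_{\pp}(N)$. Each of these ideals belongs to an eigenform $f\in S_1(N,\chi;\Fb_p)$, and by Proposition \ref{prop:pseudo} and Lemma \ref{lem:dichotomy} either $\rho_f\cong1\oplus\chi$ or $f$ is large.

\begin{defi}
The \emph{Eisenstein part} $S_{\pp}^{\Eis}(N)$ is the sum of the localizations with $\rho_f\cong 1\oplus\chi$. We denote its length by $e_{\pp}(N)$, and the total length of the other localizations by $\lambda_{\pp}(N)$.
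\end{defi}

If $\lambda_{\pp}(N)>0$, there is hence a large form of level $N$ over $\Fb_p$. By Chebotarev, $S^{\Eis}_{\pp}(N)$ is the largest submodule on which $T_s-1-\chi(s)$ is nilpotent for all but finitely many $s$. Maps commuting with all but finitely many $T_s$ therefore preserve Eisenstein parts.

\subsection{Atkin--Lehner operators}
We will need two consequences of the usual relations between Hecke and Atkin--Lehner operators.

\begin{lemma}\label{lem:symmetry}
We have $e_{\overline{\pp}}(N) = e_{\pp}(N)$.
\end{lemma}
\begin{proof}
Conjugating coefficients gives a semilinear isomorphism from $S_{\overline{\pp}}(N)$ to $S_1(N,\chi^{-1};K_{\pp}/A_{\pp})$ that commutes with the $T_s$. After the finite \'etale base change adjoining $\zeta_N$, the Fricke operator $w_N$ maps the latter module isomorphically to $S_{\pp}(N)$, and it satisfies $T_sw_N = \chi(s)w_NT_s$ (see \cite[Section 6]{Gro}). Since $\chi(s)(1+\chi(s)^{-1}) = 1+\chi(s)$, the composite matches the Eisenstein parts.
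\end{proof}

We call a prime $q\neq q_0$ \emph{level raising at $\pp$} if $q\equiv\chi(q)$ or $q\equiv\chi(q)^{-1}$ modulo $\pp$.

\begin{lemma}\label{lem:level}
Let $N=Mq$ for a prime $q\neq q_0$.
\begin{enumerate}
\item If $e_{\pp}(M) = 0$, then $U_q^2 = \chi(q)/q$ on $S_{\pp}^{\Eis}(N)$.
\item If $q$ is not level raising at $\pp$, then $e_{\pp}(N) = 2e_{\pp}(M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $\chi$ has conductor prime to $q$, the elements of $S_{\pp}(N)$ can be evaluated on triples $(E,\iota,H)$, where $\iota$ is a level $M$ structure and $H\subset E$ is a subgroup of order $q$. Let $\varphi_H\colon E\to E/H$ be the projection. Define maps $i\colon S_{\pp}(M)\to S_{\pp}(N)$, $w\colon S_{\pp}(N)\to S_{\pp}(N)$ and $\tr\colon S_{\pp}(N)\to S_{\pp}(M)$ by
\begin{align*}
(if)(E,\iota,H) &= f(E,\iota),\\
(wf)(E,\iota,H) &= \varphi_H^*f(E/H,\varphi_H\iota,E[q]/H),\\
(\tr f)(E,\iota) &= \textstyle\sum_H f(E,\iota,H).
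\end{align*}
Evaluation on Tate curves shows that these preserve cusp forms. They commute with $T_s$ for $s\nmid Np$. The definitions of $T_q$ and $U_q$ by isogenies give
\[\tr\circ\, i = q+1,\qquad \tr\circ\, wi = qT_q,\qquad w^2 = q\chi(q),\qquad i\circ\tr\circ\, w = w+qU_q.\]
Let $S'$ be the kernel of $(\tr,\tr\circ\, w)\colon S_{\pp}^{\Eis}(N)\to S_{\pp}^{\Eis}(M)^2$. It is stable under $w$, and $qU_q=-w$ on it. Hence $U_q^2 = \chi(q)/q$ on $S'$, which proves the first item.

Now assume that $q$ is not level raising. By Proposition \ref{prop:pseudo}, the operator $(U_q-1)(U_q-\chi(q))$ is nilpotent on $S'$. The polynomials $(X-1)(X-\chi(q))$ and $X^2-\chi(q)/q$ are coprime modulo $\pp$, so $S'=0$. Thus $(\tr,\tr\circ\, w)$ is injective. Its composite with $(i,wi)$ is the endomorphism
\[\begin{pmatrix} q+1 & qT_q\\ qT_q & q\chi(q)(q+1)\end{pmatrix}\]
of $S_{\pp}^{\Eis}(M)^2$. Modulo nilpotents, $T_q=1+\chi(q)$ and the determinant is the unit $q(q-\chi(q))(q\chi(q)-1)$. So $(\tr,\tr\circ\, w)$ is surjective as well.
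\end{proof}

\section{The reciprocity law}\label{sec:reciprocity}
In this section, we prove Theorem \ref{thm:reciprocity} by computing the Euler characteristic of $\omega_{\chi^{-1}}$ in $K_0(A)[\tfrac1m]$. We abbreviate $X_0(N)_A$ to $X$.

\begin{lemma}\label{lem:H0}
The $A$-module $H^0(X;\omega_{\chi^{-1}})$ is free.
\end{lemma}
\begin{proof}
By Corollary \ref{cor:finite}, the space $M_1(N,\chi^{-1};\C)$ is spanned by Eisenstein series. As $N$ is squarefree and $\chi$ has prime conductor, the forms $V_dE_{\chi^{-1}}$ for the divisors $d$ of $N/q_0$ are a basis \cite[Theorem 4.8.1]{DiSh}. They are defined over $A$ by the expansion principle. The matrix of Fourier coefficients $a_{d'}(V_dE_{\chi^{-1}})$, where $d$ and $d'$ divide $N/q_0$, is unitriangular with entries in $A$. So a linear combination of these forms is defined over $A$ only if its coefficients lie in $A$.
\end{proof}

\begin{lemma}\label{lem:K0}
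The line bundles $\omega_{\chi^{-1}}$ and $\omega_\varepsilon$ have the same class in $K_0(X)[\tfrac1m]$.
\end{lemma}
\begin{proof}
We have $\omega_{\chi^{-1}}\cong\omega_\varepsilon\tensor\LL$, where $\LL$ is the eigensheaf of $\pi_*\OO$ for the even character $\chi^{-1}\varepsilon = \chi^{m-1}$. The $m$-th power of this character is trivial, so $\LL^{\tensor m}\cong\OO_X$ by Lemma \ref{lem:free}. Thus the class $u=[\LL]$ satisfies
\[(u-1)(1+u+\dots+u^{m-1}) = 0.\]
The scheme $X$ is noetherian of finite dimension and has an ample line bundle, so the class $u-1$ of rank zero is nilpotent \cite[Chapter V, \S 3]{FL}. The second factor is therefore the sum of $m$ and a nilpotent element, and hence a unit in $K_0(X)[\tfrac1m]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reciprocity}]
By \eqref{eq:duality} and Corollary \ref{cor:finite}, the module $S_1(N,\chi;K/A)$ is finite, and
\[n_{\pp} = e_{\pp}(N)+\lambda_{\pp}(N)\]
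is the length of $P(N)$ at $\pp$. Consider the homomorphism
\[K_0(X)\xrightarrow{R\Gamma}K_0(A)\xrightarrow{\det}\Pic(A).\]
As $\det(A/\pp) = \pp^{-1}$, Lemma \ref{lem:H0} shows that it sends $\omega_{\chi^{-1}}$ to the class of $\prod_{\pp}\pp^{n_{\pp}}$. It sends $\omega_\varepsilon$ to the trivial class, because $X$ and $\omega_\varepsilon$ arise by flat base change from the principal ideal domain $\Z[\tfrac1{6mN}]$. The theorem now follows from Lemma \ref{lem:K0}.
\end{proof}

\section{Eisenstein torsion}\label{sec:eisenstein}
To make use of the reciprocity law, we need exact control of the Eisenstein part at all primes at once. The goal of this section is Theorem \ref{thm:prescribed}, which provides it. We first determine when the Eisenstein part is nonzero, and then bound its length by Galois cohomology.

\subsection{Constant terms}
Let $f$ be a modular form of weight one over $\C$, and let $a$ and $c$ be coprime integers. We write $\ct_f(a,c)$ for the constant term of $f|_1\gamma$, where $\gamma\in SL_2(\Z)$ has first column $(a,c)$. If $f\in M_1(N;A)$, these numbers lie in $A[\zeta_N]$, and the reduction of $f$ modulo $\pp$ is cuspidal if and only if they all vanish modulo $\pp$.

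Let $q$ be a prime. Writing $\left(\begin{smallmatrix}q&0\\0&1\end{smallmatrix}\right)\gamma$ as the product of an element of $SL_2(\Z)$ and an upper triangular matrix, we get
\[\ct_{V_qf}(a,c) = \begin{cases}\ct_f(a,c/q) & \text{if } q|c,\\ q^{-1}\ct_f(qa,c) & \text{if } q\nmid c.\end{cases}\]
The group $\Gamma_0(q_0)$ has two cusps, and the Fricke operator sends $E_\chi$ to a multiple of $E_{\chi^{-1}}$. This gives the classical formula
\begin{equation}\label{eq:ctE}
\ct_{E_\chi}(a,c) = \begin{cases}\tfrac12\chi(a)^{-1}L(0,\chi) & \text{if } q_0|c,\\ \tfrac12\,\theta\,\chi(c)L(0,\chi^{-1}) & \text{if } q_0\nmid c.\end{cases}
\end{equation}
Here $\pm q_0\theta$ is the Gauss sum of $\chi$, so $\theta$ is a unit away from $q_0$.

Choose $u_q\in\{1,\chi(q)\}$ for every prime $q$ dividing $N/q_0$, and set
\[E_u = \prod_{q}\big(1-\chi(q)u_q^{-1}V_q\big)E_\chi.\]
This form has $a_1=1$ and eigenvalues $T_s=1+\chi(s)$, $U_{q_0}=1$ and $U_q=u_q$. By the formulae above, $\ct_{E_u}(a,c)$ is the product of $\ct_{E_\chi}(a,c)$ and one factor for each $q$, given by the following table.
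\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c|c|c|c|c|}
\hline
 & q_0|c,\ q|c & q_0|c,\ q\nmid c & q_0\nmid c,\ q|c & q_0\nmid c,\ q\nmid c\\ \hline
u_q=\chi(q) & 0 & 1-q^{-1}\chi(q)^{-1} & 1-\chi(q)^{-1} & 1-q^{-1}\\ \hline
u_q=1 & 1-\chi(q) & 1-q^{-1} & 0 & 1-q^{-1}\chi(q)\\ \hline
\end{array}
\end{equation}

We call a prime $\pp\nmid 6mq_0$ of $K$ \emph{regular} if it does not divide $L(0,\chi)L(0,\chi^{-1})$. All but finitely many primes are regular.

\begin{prop}\label{prop:criterion}
Let $\pp\nmid 6mN$ be regular, and assume that $\chi(q)\neq 1$ for all primes $q$ dividing $N/q_0$. Then $e_{\pp}(N)>0$ if and only if $N/q_0$ has two distinct prime factors $q$ and $q'$ with $q\equiv\chi(q)^{-1}$ and $q'\equiv\chi(q')$ modulo $\pp$.
\end{prop}
\begin{proof}
We claim that $e_{\pp}(N)>0$ if and only if some $E_u$ is cuspidal modulo $\pp$. The ``if'' part is clear. Conversely, let $f\in S_1(N,\chi;\Fb_p)$ be an eigenvector of $\T_{\pp}(N)$ with $\rho_f\cong1\oplus\chi$. By Proposition \ref{prop:pseudo}, the eigenvalue of $U_q$ is $1$ or $\chi(\phi)$, for every Frobenius lift $\phi$ at $q$. For $q=q_0$ the value $\chi(\phi)$ varies with $\phi$, so the eigenvalue is $1$. Hence $f$ has the same eigenvalues as some $E_u$. The coefficients of index prime to $p$ of $f-a_1(f)E_u$ then vanish, and Lemma \ref{lem:theta} gives $f=a_1(f)E_u$. This proves the claim.

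The numbers \eqref{eq:ctE} and $1-\chi(q)^{\pm1}$ are units above $\pp$, and we can prescribe freely which prime factors of $N$ divide $c$. By \eqref{eq:table}, the constant terms of $E_u$ with $q_0|c$ thus all vanish modulo $\pp$ if and only if some $q$ with $u_q=\chi(q)$ satisfies $q\equiv\chi(q)^{-1}$. Those with $q_0\nmid c$ all vanish if and only if some $q'$ with $u_{q'}=1$ satisfies $q'\equiv\chi(q')$.
\end{proof}

\subsection{The choice of auxiliary primes}\label{sec:auxiliary}
Let $K_\chi$ be the cyclic extension of $\Q$ of degree $2m$ cut out by $\chi$. It is a CM field, ramified only at $q_0$. Let $h_\chi$ be its class number.

\begin{defi}
A prime $\rr$ of $K$ is \emph{good} if it is regular and lies over a prime $r$ that splits completely in $K$ and does not divide $6mq_0(q_0-1)h_\chi$. A prime $q_1\nmid 6mq_0r$ is \emph{adapted} to $\rr$ if $\chi(q_1)$ has order $2m$ and $q_1\chi(q_1)\equiv 1\bmod\rr^2$.
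\end{defi}

For the rest of this section, we fix a good $\rr$ and an adapted $q_1$, and set $M=q_0q_1$. We identify the completion of $\Z[\zeta_m]$ at $\rr$ with $\Z_r$, so that $\chi$ becomes a character of order $2m$ with values in $\Z_r^\times$ or $\F_r^\times$. Note that $q_1$ has order $2m$ in $\F_r^\times$. We write $\kappa$ for the cyclotomic character modulo $r$ and fix a complex conjugation $j$.

\begin{lemma}\label{lem:cft}
Let $r\nmid N$ and $\eta=\chi^{\pm1}$. The dimension of $H^1(G_N;\F_r(\eta))$ is the number of primes $q$ dividing $N/q_0$ with $\eta(q)=q$ in $\F_r$.
\end{lemma}
\begin{proof}
Since $r\nmid 2m$, the group consists of the $\Gal(K_\chi/\Q)$-equivariant homomorphisms from the ray class group $\Cl_N(K_\chi)$ to $\F_r(\eta)$. Tensor the exact sequence
\[\OO_{K_\chi}^\times\to\prod_{q|N}(\OO_{K_\chi}/q)^\times\to\Cl_N(K_\chi)\to\Cl(K_\chi)\to 0\]
with $\Z_r$ and take $\eta$-eigenspaces. The class group disappears as $r\nmid h_\chi$. So do the units, as $\eta$ is odd and $\zeta_r\notin K_\chi$. The factor at $q_0$ disappears as well, because $q_0$ is totally ramified and $r\nmid q_0(q_0-1)$. For $q\neq q_0$, the factor is induced from the multiplicative group of a residue field, on which $\Frob_q$ acts by the $q$-th power. It contributes one dimension if $\eta(q)=q$ in $\F_r$, and none otherwise.
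\end{proof}

In particular, $H^1(G_M;\F_r(\chi))=0$, while $H^1(G_M;\F_r(\chi^{-1}))$ is one-dimensional. A generator of the latter group defines a non-split representation $W=\F_r^2$ of $G_M$ of the form
\[g\mapsto\begin{pmatrix}1&b(g)\\0&\chi(g)\end{pmatrix},\]
which we normalize by $b(j)=0$. Its Tate dual $Y=\Hom(W,\mu_r)$ is a non-split extension of $\F_r(\kappa)$ by $Y_0=\F_r(\chi^{-1}\kappa)$.

\begin{lemma}\label{lem:dualclass}
There is a nonzero class $y\in H^1(\Q;Y)$ whose restriction to $\Q_v$ is orthogonal to the unramified classes in $H^1(\Q_v;W)$ for every prime $v\neq q_1$.
\end{lemma}
\begin{proof}
Let $\LL_v\subset H^1(\Q_v;W)$ be the group of unramified classes for the primes $v\neq q_1$, and let $\LL_v=0$ for $v=q_1$ and $v=\infty$. The formula of Greenberg and Wiles (see \cite[Proposition 1.6]{Wil95} and \cite[Section 2.3]{DDT}) reads
\[\frac{|H^1_{\LL}(\Q;W)|}{|H^1_{\LL^\perp}(\Q;Y)|} = \frac{|H^0(\Q;W)|}{|H^0(\Q;Y)|}\prod_v\frac{|\LL_v|}{|H^0(\Q_v;W)|}.\]
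The first factor on the right is $r$. The local factors are $1/r$ at $q_1$ and at $\infty$, and $1$ elsewhere. Thus the dual Selmer group $H^1_{\LL^\perp}(\Q;Y)$ is nonzero.
\end{proof}

We fix such a class $y$. It is unramified outside $Mr$. Let $\Sigma$ be the finite set of those primes $\pp\nmid 6mMr$ of $K$ which are not regular or at which $q_1$ is level raising.

\begin{defi}\label{def:transverse}
A prime $q_2\nmid 6mMr$ is \emph{transverse} if
\begin{enumerate}
\item $\chi(q_2)$ has order $2m$, and $q_2-\chi(q_2)$ lies in $\rr$ but not in $\rr^2$,
\item $q_2\equiv 1\bmod\pp$ for all $\pp\in\Sigma$, and
\item the restriction of $y$ to $\Q_{q_2}$ is nonzero.
\end{enumerate}
\end{defi}

\begin{lemma}\label{lem:chebotarev}
Every class in $(\Z/m)^\times$ contains a set of transverse primes of positive density.
\end{lemma}
\begin{proof}
The given class and the first two conditions can be imposed by congruences to pairwise coprime moduli, namely $m$, $q_0$, $r^2$ and the primes below $\Sigma$. Choose $\sigma\in\Gal(\overline{\Q}/\Q)$ whose action on $\Q^{\mathrm{ab}}$ realizes these congruences. Then $\chi(\sigma)=\kappa(\sigma)\neq 1$ in $\F_r$, and hence $Y=Y_0\oplus(\sigma-1)Y$.

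Let $Q'$ be the compositum of $\Q^{\mathrm{ab}}$ and the field cut out by $W$. As $W$ is unramified at $r$, an inertia group at $r$ is central in $\Gal(Q'/\Q)$. It acts on $Y$ by the nontrivial scalar character $\kappa$. This implies $H^1(\Gal(Q'/\Q);Y)=0$. So a cocycle representing $y$ maps $\Gal(\overline{\Q}/Q')$ onto a nonzero submodule of $Y$, which contains $Y_0$ because $Y$ is non-split.

Choose $\tau\in\Gal(\overline{\Q}/Q')$ with $0\neq y(\tau)\in Y_0$. Since $y(\tau\sigma)=y(\tau)+y(\sigma)$, at least one of $y(\sigma)$ and $y(\tau\sigma)$ is not in $(\sigma-1)Y$. Now apply Chebotarev's theorem to the corresponding element $\sigma$ or $\tau\sigma$.
\end{proof}

\subsection{The length of the Eisenstein part}
We fix a transverse prime $q_2$ and set $N=Mq_2$. Like $q_1$, it has order $2m$ in $\F_r^\times$. The purpose of the third condition in Definition \ref{def:transverse} is the following rigidity statement.

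\begin{prop}\label{prop:rigid}
Let $R$ be a local $\Z_r$-algebra of length two with residue field $\F_r$. Let $t\colon G_N\to R$ be a pseudo-character with determinant $\chi$ that reduces to $1+\chi$. If $t(\phi)=1+\chi(\phi)$ for a Frobenius lift $\phi$ at $q_1$, then $t=1+\chi$.
\end{prop}
\begin{proof}
We first translate $t$ into a cohomology class, following \cite[Section 2.2]{Wil88}. Let $\varpi$ generate the maximal ideal of $R$. As the two residual characters are distinct, $t$ and $\chi$ are the trace and determinant of a homomorphism
\[g\mapsto\begin{pmatrix}a(g)&\beta(g)\\ \beta'(g)&d(g)\end{pmatrix}\]
to a generalized matrix algebra \cite[Theorem 1.4.4]{BC}. Here $a$ and $d$ take values in $R$, while $\beta$ and $\beta'$ take values in two $R$-modules with a pairing to $R$. We use the idempotents $\tfrac12(1\pm j)$, so that $j$ is sent to the diagonal matrix with entries $1$ and $-1$. Then
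\[a(g) = \tfrac12\big(t(g)+t(jg)\big)\qquad\text{and}\qquad \beta(g)\beta'(h) = a(gh)-a(g)a(h).\]
Thus $d\equiv\chi\bmod\varpi$, and we can write $a(g)=1+\varpi\alpha(g)$ and $\beta(g)\beta'(h)=\varpi\xi(g,h)$ with continuous $\F_r$-valued functions $\alpha$ and $\xi$. Matrix multiplication gives $\xi(j,h)=\xi(g,j)=0$ and
\begin{align*}
\alpha(gh) &= \alpha(g)+\alpha(h)+\xi(g,h),\\
\xi(gg',h) &= \xi(g',h)+\chi(g')\xi(g,h),\\
\xi(g,hh') &= \xi(g,h)+\chi(h)\xi(g,h').
\end{align*}
By the second identity, $\xi(-,h)$ defines an extension of $\F_r(\chi)$ by $\F_r$. By Lemma \ref{lem:cft}, the group $H^1(G_N;\F_r(\chi^{-1}))$ is still one-dimensional. As both functions vanish at $j$, it follows that $\xi(-,h)$ is a multiple of $b$, say $\xi(g,h)=b(g)\gamma(h)$. The other two identities now say that the column vector $z=(\alpha,\gamma)$ is a cocycle of $G_N$ with values in $W$. Moreover, $\gamma(j)=0$. Solving $ad-\beta\beta'=\chi$ for $d$, we obtain
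\begin{equation}\label{eq:trace}
t(g) = 1+\chi(g)+\varpi\big((1-\chi(g))\alpha(g)+b(g)\gamma(g)\big).
\end{equation}
It thus suffices to show that $z=0$.

Next we study $z$ locally. It is unramified at all primes not dividing $N$, including $r$. At $q_0$, both $\chi^{-1}\kappa$ and $\kappa$ are nontrivial, the latter since $r\nmid q_0-1$. So $H^0(\Q_{q_0};Y)=0$. By local duality and the local Euler characteristic formula, every class in $H^1(\Q_{q_0};W)$ is then unramified.

At $q_1$, the element $\chi(q_1)=q_1^{-1}$ of $\F_r$ is different from $1$ and from $q_1$. Hence $\F_r(\chi)$ has no local cohomology, and $H^1(\Q_{q_1};W)=H^1(\Q_{q_1};\F_r)$ consists of unramified homomorphisms. Since $W=\F_r\oplus(\phi-1)W$, the class of $z$ is locally trivial if and only if $z(\phi)$ lies in $(\phi-1)W$. This line is spanned by $(b(\phi),\chi(\phi)-1)$. By \eqref{eq:trace}, it contains $z(\phi)$ exactly when $t(\phi)=1+\chi(\phi)$. So $z$ is trivial at $q_1$.

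The local Tate pairings of $z$ and $y$ therefore vanish at all places other than $q_2$. As they sum to zero, the pairing at $q_2$ vanishes as well. The unramified classes in $H^1(\Q_{q_2};Y)$ form the one-dimensional space $Y/(\Frob_{q_2}-1)Y$, which is spanned by $y$ because $q_2$ is transverse. Its orthogonal complement consists of the unramified classes, so $z$ is unramified at $q_2$.

Thus $\gamma$ defines a class in $H^1(G_M;\F_r(\chi))=0$, and $\gamma(j)=0$ gives $\gamma=0$. Then $\alpha$ is a homomorphism $G_N\to\F_r$. It vanishes since $r\nmid N\varphi(N)$.
\end{proof}

\begin{prop}\label{prop:lengthone}
We have $e_{\rr}(M)=0$ and $e_{\rr}(N)=1$.
\end{prop}
\begin{proof}
Proposition \ref{prop:criterion} gives $e_{\rr}(q_0q_1)=e_{\rr}(q_0q_2)=0$ and $e_{\rr}(N)>0$. Let $\T$ be the quotient of $\T_{\rr}(N)$ that acts faithfully on $S_{\rr}^{\Eis}(N)$. By Lemma \ref{lem:level},
\begin{equation}\label{eq:new}
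U_{q_1}^2 = \chi(q_1)/q_1\qquad\text{and}\qquad U_{q_2}^2=\chi(q_2)/q_2
\end{equation}
in $\T$. We saw in the proof of Proposition \ref{prop:criterion} that $U_{q_0}\equiv 1$ and that $U_{q_i}\equiv 1$ or $\chi(q_i)$, for $i=1,2$, modulo any maximal ideal. As $\chi(q_i)^2\neq 1$, the relations \eqref{eq:new} force $U_{q_1}\equiv\chi(q_1)$ and $U_{q_2}\equiv 1$. So $\T$ is local with residue field $\F_r$.

Suppose that $\T\neq\F_r$. Then it has a quotient $R$ of length two, in which $r^2=0$. As $q_1$ is adapted, $U_{q_1}^2=\chi(q_1)^2$ in $R$, and hence $U_{q_1}=\chi(q_1)$. By item 3 of Proposition \ref{prop:pseudo}, the pseudo-character $t\colon G_N\to R$ satisfies $t(\phi)=1+\chi(\phi)$ for a Frobenius lift $\phi$ at $q_1$. Proposition \ref{prop:rigid} gives $t=1+\chi$.

In $R$, we now have $T_s=1+\chi(s)$, and $(U_q-1)(U_q-\chi(\phi))=0$ for every Frobenius lift $\phi$ at a prime $q|N$. For $q=q_0$ and $q=q_2$, we can take $\phi$ with $\chi(\phi)\neq1$. Then the second factor is a unit, and so $U_q=1$. Thus all generators of $R$ lie in the image of $\Z_r$, which means that $R=\Z/r^2$. But \eqref{eq:new} gives $q_2=\chi(q_2)$ in $R$, contrary to the choice of $q_2$.

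Hence $\T=\F_r$, and $S_{\rr}^{\Eis}(N)$ consists of forms over $\F_r$ with a fixed system of eigenvalues for all $T_s$ and $U_q$. By Lemma \ref{lem:theta}, such a form is determined by its coefficient $a_1$.
\end{proof}

We have no control over $e_{\pp}(N)$ if $\pp$ is not regular. These primes cancel, however, when we compare the levels $N$ and $M$.

\begin{thm}\label{thm:prescribed}
Let $\rr$ be good, let $q_1$ be adapted to $\rr$ and let $q_2$ be transverse. Set $M=q_0q_1$ and $N=q_0q_1q_2$. For every prime $\pp\nmid 6mN$ of $K$, we have
\[e_{\pp}(N)-2e_{\pp}(M) = \begin{cases}1&\text{if }\pp=\rr\text{ or }\pp=\overline{\rr},\\ 0&\text{otherwise.}\end{cases}\]
\end{thm}
\begin{proof}
The first case follows from Proposition \ref{prop:lengthone} and Lemma \ref{lem:symmetry}.

The primitive $2m$-th root of unity $\chi(q_2)$ has distinct reductions in $\F_r$ modulo the distinct primes above $r$. So among these primes, $q_2$ is level raising only at $\rr$ and $\overline{\rr}$. It is not level raising at any $\pp\in\Sigma$, since $q_2\equiv 1\not\equiv\chi(q_2)^{\pm1}$ there. Lemma \ref{lem:level} thus settles the primes in $\Sigma$ and the other primes above $r$.

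Every remaining prime $\pp$ is regular, and $q_1$ is not level raising at it. By Proposition \ref{prop:criterion}, we have $e_{\pp}(N)=e_{\pp}(M)=0$.
\end{proof}

\section{Existence results}\label{sec:existence}
In this section, we combine Theorems \ref{thm:reciprocity} and \ref{thm:prescribed}. Since the Eisenstein part is symmetric under complex conjugation, we need class group characters with the same symmetry. These will come from totally real cubic fields.

\subsection{Cubic fields and class group characters}
\begin{lemma}\label{lem:cubic}
For every $B\geq 5$ there is a totally real cubic field $C$ in which $2$ and $3$ are unramified, no prime is totally ramified, and no prime $p\leq B$ is inert.
\end{lemma}
\begin{proof}
Let $b$ be the product of the primes up to $B$. Choose $a$ with $a\equiv 1\bmod b$ and $a\equiv 0\bmod (27b-1)$, and consider
\[F(X) = X^3+X^2-aX+b.\]
For large $a$, no divisor of $b$ is a root and $F(1)<0<F(0)$. So $F$ is irreducible with three real roots. Let $C$ be the field that it defines.

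Modulo a prime $p\leq B$, we have $F\equiv X(X^2+X-1)$. Thus $F$ has a root in $\Z_p$, and it is separable modulo $2$ and modulo $3$. If a prime $p$ were totally ramified, $F$ would be the cube of a linear polynomial modulo $p$. Comparing coefficients, $p$ would divide both $3a+1$ and $27b-1$. This is impossible, as $27b-1$ divides $a$.
\end{proof}

Fix such a field $C$ and let $L$ be its Galois closure. All inertia groups in $\Gal(L/\Q)$ have order at most $2$. As some prime ramifies, $\Gal(L/\Q)\cong S_3$, and $L$ is unramified over its real quadratic subfield. The discriminant $m$ of this subfield is prime to $6$, and $\Q(\sqrt m)$ is contained in $K=\Q(\zeta_m)$. Hence $LK/K$ is an unramified cyclic extension of degree $3$. Its Artin map is a surjection
\[\psi\colon\Cl(K)\to\Gal(LK/K)\cong\Z/3.\]

\begin{lemma}\label{lem:psi}
For every prime $\pp$ of $K$, we have $\psi(\overline{\pp})=\psi(\pp)$. If $\psi(\pp)\neq 0$, then the prime $p$ below $\pp$ is inert in $C$.
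\end{lemma}
\begin{proof}
The group $\Gal(LK/K)$ embeds into $\Gal(L/\Q)$, in which complex conjugation is trivial. This gives the first claim. If $\psi(\pp)\neq0$, a decomposition group at $p$ in $S_3$ contains a $3$-cycle. The inertia group is normal in it and has order at most $2$, so it is trivial. Hence the decomposition group is cyclic of order $3$.
\end{proof}

\subsection{Large eigenforms}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $B\geq5$. Take $C$, $L$, $m$, $K$ and $\psi$ as above. We choose three primes in turn.

Let $Q_0$ be the set of primes $q_0>B$ that split completely in $LK$ and satisfy $q_0\equiv 11\bmod 12$. It has positive density, since $LK$ is unramified at $2$ and $3$ and hence linearly disjoint from $\Q(\zeta_{12})$. For $q_0\in Q_0$, the number $2m$ divides $q_0-1$, and we fix a character $\chi$ modulo $q_0$ of order $2m$. By Chebotarev, we can also fix a good prime $\rr$ with $\psi(\rr)\neq0$.

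Let $Q_1(q_0)$ be the set of primes $q_1>q_0$ that are adapted to $\rr$ and inert in $\Q(\sqrt m)$. These are congruence conditions modulo $q_0$, $r^2$ and $m$, so this set has positive density.

For $q_1\in Q_1(q_0)$, Lemma \ref{lem:chebotarev} provides a set $Q_2(q_0,q_1)$ of positive density, consisting of transverse primes $q_2>q_1$ that are inert in $\Q(\sqrt m)$.

Take any such triple, and set $M=q_0q_1$ and $N=q_0q_1q_2$. No prime dividing $6mN$ is inert in $C$. Indeed, $2$ and $3$ are less than $B$, the primes dividing $m$ ramify in $L$, the prime $q_0$ splits, and the Frobenius elements of $q_1$ and $q_2$ are transpositions. By Lemma \ref{lem:psi}, the character $\psi$ vanishes on all primes above $6mN$, and so it factors through $\Pic(\Z[\zeta_m,\tfrac1{6mN}])$. As $3\nmid m$, Theorem \ref{thm:reciprocity} gives
\[\sum_{\pp\nmid 6mN}\big(e_{\pp}(N')+\lambda_{\pp}(N')\big)\psi(\pp)=0\qquad\text{for } N'=N\text{ and }N'=M.\]
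We subtract twice the second relation from the first. Theorem \ref{thm:prescribed} and Lemma \ref{lem:psi} then yield
\[\sum_{\pp\nmid 6mN}\big(\lambda_{\pp}(N)-2\lambda_{\pp}(M)\big)\psi(\pp) = -\psi(\rr)-\psi(\overline{\rr}) = -2\psi(\rr)\neq 0.\]
So there is a prime $\pp\nmid 6mN$ with $\psi(\pp)\neq0$ for which $\lambda_{\pp}(N)>0$ or $\lambda_{\pp}(M)>0$. The prime $p$ below $\pp$ is inert in $C$, and hence $p>B$. In either case there is a large cuspidal eigenform of level $N$ over $\Fb_p$, since a form of level $M$ is also one of level $N$. This proves the first item.

For the second item, let $\mathcal{N}(q_0,q_1,q_2)$ be the set of all $n$ whose least prime factors in $Q_0$, in $Q_1(q_0)$ and in $Q_2(q_0,q_1)$ are $q_0$, $q_1$ and $q_2$, respectively. These sets are pairwise disjoint. Each of them is defined by divisibility by $q_0q_1q_2$ and by indivisibility by finitely many other primes. Their densities add up to $1$, because $\prod_{q\in Q}(1-\tfrac1q)=0$ for every set $Q$ of primes of positive density.

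For each triple, fix a prime $p>B$ as above. It differs from $q_0$, $q_1$ and $q_2$, so its multiples have relative density at most $1/p$ in $\mathcal{N}(q_0,q_1,q_2)$. For every other $n$ in this set, our form of level $N$ is a large eigenform of level $n$. Thus the set of $n$ with the required property has lower density at least $1-1/B$. As this set shrinks when $B$ grows, we can let $B$ tend to infinity and see that it has density $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:galois}]
Let $B$ be larger than the given primes, and let $f$ be a form of level $N=q_0q_1q_2$ as just constructed. Consider the field cut out by the projectivization of $\rho_f$. By Proposition \ref{prop:pseudo}, it is unramified outside $N$, and every element $\sigma$ of an inertia group has eigenvalues $1$ and $\chi(\sigma)$. So the order of $\rho_f(\sigma)$ divides $2mp$. This number is prime to $N$, and hence the ramification is tame.
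\end{proof}

\begin{remark}
The prime $r$ only serves to create Eisenstein torsion in a nontrivial ideal class. The prime $p$ at which the large form appears need not be related to $r$.
\end{remark}

\subsection{The failure of the splitting of $\Tmf_1(n)$}
It remains to prove Theorem \ref{thm:tmf}, for which the table of constant terms is enough.

\begin{proof}[Proof of Theorem \ref{thm:tmf}]
Fix a prime $m\geq 7$ different from $l$. By the density argument above, almost all $n$ prime to $l$ have prime factors $q_0$ and $q$ with
\[q_0\equiv 1\bmod m,\qquad q_0\equiv 11\bmod 12\qquad\text{and}\qquad q\equiv 1\bmod 2lq_0.\]
Let $\chi$ be a character modulo $q_0$ of order $2m$, so that $\chi(q)=1$. The form $E_\chi-V_qE_\chi$ has Fourier coefficients in $\Z[\zeta_m]$ and $a_1=1$. By \eqref{eq:ctE} and \eqref{eq:table}, all its constant terms are multiples of $(q-1)/2$ in $\Z[\zeta_{mn},\tfrac1n]$. Its reduction modulo a prime above $l$ is therefore a cuspidal eigenform $f$ of level $n$ with $\rho_f\cong1\oplus\chi$.

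Suppose that $\Tmf_1(n)$ splits at $l$. By \cite[Theorem 1.3]{Mei}, the group $H^1(X_1(n);\omega)$ has no $l$-torsion. By Lemma \ref{lem:lift}, the representation $1\oplus\chi$ is then the semisimplified reduction of an irreducible representation $\rho$ with finite image in characteristic zero. The projective image of $\rho$ has an element of order divisible by $m\geq7$, so it is dihedral. Hence $\tr\rho$ vanishes outside a subgroup of index $2$, and the reduction of $\chi$ equals $-1$ there. As the complement of this subgroup generates the whole group, the reduction of $\chi^2$ is trivial. This is a contradiction, since it has order $m$.
\end{proof}

\end{document}
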